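\documentclass[10pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Teich}{\mathcal{T}(\Sigma)}
\newcommand{\vv}{\mathsf{v}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSp}{PSp}
\DeclareMathOperator{\PSO}{PSO}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\CR}{cr}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
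\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\title{Hitchin representations are determined by the Levi form of their energy on Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A Hitchin representation of a closed surface group into a split simple group $G$ defines an energy functional on Teichm\"uller space. We prove that this functional, and even its Levi form on any open set, determines the representation up to automorphisms of $G$ and, in genus two, the hyperelliptic involution. This answers a question of Slegers. The main step is to find all polynomial relations between the Jordan projections of non-separating simple closed curves under any finite collection of Hitchin representations. As a corollary we obtain simple length rigidity for every positive homogeneous polynomial length function, in every genus and for every $G$.
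\end{abstract}

\section{Introduction}\label{sec:intro}
Fix a closed oriented surface $\Sigma$ of genus $g\geq 2$ and put $\Gamma=\pi_1(\Sigma)$. Let $G$ be the group of real points of a split simple group of adjoint type, for instance $\PGL(n,\R)$, and give its symmetric space $G/K$ the Killing metric. A Hitchin representation $\rho\colon\Gamma\to G$ defines a function $E_\rho$ on Teichm\"uller space $\Teich$, whose value at $[J]$ is the energy of the $\rho$-equivariant harmonic map $(\widetilde\Sigma,J)\to G/K$. Slegers \cite{SlegersPsh} proved that $E_\rho$ is strictly plurisubharmonic for representations into $\PSL(n,\R)$, $\PSp(2n,\R)$, $\PSO(n,n+1)$ and $\mathrm{G}_2$. In these cases the Levi form $\omega_\rho=i\partial\overline\partial E_\rho$ is a K\"ahler form on $\Teich$. We show that $\rho$ can be recovered from it. When $g=2$ we write $\iota$ for an automorphism of $\Gamma$ representing the hyperelliptic involution.

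\begin{theorem}\label{thm:main}
For Hitchin representations $\rho,\sigma\colon\Gamma\to G$ the following are equivalent.
\begin{enumerate}[label=(\roman*),nosep]
\item $E_\rho=E_\sigma$.
\item $\omega_\rho=\omega_\sigma$ on some non-empty open subset of $\Teich$.
\item There is $\psi\in\Aut(G)$ such that $\sigma=\psi\circ\rho$, or $g=2$ and $\sigma=\psi\circ\rho\circ\iota$.
\end{enumerate}
\end{theorem}

For $\PSL(n,\R)$ and $g\geq3$, condition (iii) says that $\sigma$ is conjugate in $\PGL(n,\R)$ to $\rho$ or to its contragredient. In fact we prove a stronger statement, in which the groups may differ. Call two Hitchin representations $\rho,\sigma$ \emph{equivalent} if an isomorphism between their Zariski closures carries $\rho$ to $\sigma$ or, when $g=2$, to $\sigma$ or $\sigma\circ\iota$. Equivalent representations have proportional energy functionals.

\begin{theorem}\label{thm:independent}
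The Levi forms of pairwise inequivalent Hitchin representations into split simple groups are linearly independent on every non-empty open subset of $\Teich$.
\end{theorem}

Labourie \cite{LabourieEnergy} proved that $E_\rho$ is proper and proposed to parametrise Hitchin components by means of its critical points. These are not unique in general when the rank is at least three \cite{SagmanSmillie}. In \cite{SlegersSpectrum} Slegers asked whether the whole function $E_\rho$ determines $\rho$. He proved the analogous statement for Kleinian surface groups, using \cite{BridgemanCanary}. For Hitchin representations he singled out a second open question as the obstacle \cite[Section 7]{SlegersSpectrum}: is $\rho$ determined by the translation lengths in $G/K$ of the simple closed curves?

If all closed curves are allowed, then translation lengths determine a Zariski dense representation up to automorphisms, by Dal'Bo and Kim \cite{DalboKim}. For simple curves the closest result is due to Bridgeman, Canary and Labourie \cite{BCL}. They prove rigidity for spectral radii and for traces when the group is $\PSL(n,\R)$ and $g\geq3$, and for Hilbert lengths when moreover $n=3$. The recent preprint \cite{Hilbert} treats Hilbert lengths for all $n$, again with $g\geq 3$. These lengths are linear functions of the Jordan projection $\lambda$, whereas the translation length is its Euclidean norm $|\lambda|$.

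Our third theorem deals with all polynomials in $\lambda$ at once. We call a tuple of Hitchin representations a Hitchin representation into the product group. Let $\cS\subset\Gamma$ be the set of elements freely homotopic to non-separating simple closed curves, and put
\[
\bar\lambda_\rho(\gamma)=\begin{cases}\lambda(\rho(\gamma))&\text{if }g\geq3,\\[2pt]
\frac12\big(\lambda(\rho(\gamma))+\lambda(\rho(\iota\gamma)^{-1})\big)&\text{if }g=2.\end{cases}
\]
The hyperelliptic involution reverses every non-separating simple closed curve \cite{HaasSusskind}, so $\bar\lambda_\rho=\lambda\circ\rho$ on $\cS$ in every genus.

\begin{theorem}\label{thm:simple}
Let $\rho$ be a Hitchin representation into a finite product of split simple adjoint groups. The Zariski closure of $\{\lambda(\rho(\gamma))\mid\gamma\in\cS\}$ in the Cartan subspace is the linear span of $\bar\lambda_\rho(\Gamma)$.
\end{theorem}

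Thus for $g\geq3$ a polynomial identity between logarithms of eigenvalues that holds on simple curves holds on all curves.

Two ideas in the proof are familiar. Expansions of eigenvalues along the curves $ab^n$ are used in \cite{BridgemanCanary,BCL}, and the passage from Dehn twists to twist flows goes back to Goldman \cite{Goldman}. The new step is to study the Zariski closures of the sets of attracting flags of simple curves. These varieties are swept out by curves to which the construction of Leznov and Saveliev \cite{LeznovSaveliev} attaches solutions of the Toda equations. A relation between simple lengths forces these solutions, and then the representation, into a smaller group.

We derive three corollaries. Corollary \ref{cor:length} is a general simple length rigidity theorem, which answers the second question of Slegers. Corollary \ref{cor:kahler} classifies the K\"ahler manifolds $(\Teich,\omega_\rho)$. Corollary \ref{cor:finite} shows that finitely many values of $E_\rho$ suffice in Theorem \ref{thm:main}.

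Section \ref{sec:flags} collects facts on flags and Hitchin representations, and Section \ref{sec:toda} contains the argument with the Toda equations. Theorem \ref{thm:simple} is proved in Section \ref{sec:simple}. Section \ref{sec:energy} recovers simple lengths from the Levi form. The remaining theorems and the corollaries are proved in Section \ref{sec:proof}.

\section{Flag varieties}\label{sec:flags}
From now on $G$ may be a finite product of groups as above. Write $\g=\fn^-\oplus\fa\oplus\fn^+$, with simple roots $\Pi$ and open Weyl chamber $\fa^+$. Let $N^-,T,N^+$ be the corresponding subgroups of the complexification $G_\C$. A subspace of $\fa$ is \emph{rational} if it is cut out by characters of $T$.

Define $h\in\fa$ by $\alpha(h)=1$ for $\alpha\in\Pi$, and let $\g_j\subset\g_\C$ be the $j$-eigenspace of $\ad h$. We have $h=\sum_{\alpha\in\Pi}h_\alpha$, where $h_\alpha$ is a positive multiple of the coroot of $\alpha$. For $u\in\fa_\C$ we write $u=\sum u_\alpha h_\alpha$. So the coordinate $u_\alpha$ is a multiple of a fundamental weight, and should not be confused with $\alpha(u)$. Choose root vectors $e_\alpha,f_\alpha$ for $\pm\alpha$ such that $[e_\alpha,f_\alpha]=h_\alpha$ and the Cartan involution maps $e_\alpha$ to $-f_\alpha$. Then $e=\sum e_\alpha$, $h$ and $f=\sum f_\alpha$ span the Lie algebra of the principal $\PGL(2,\R)$. Let $\theta$ be the automorphism of $G$ that permutes the $e_\alpha$, and the $f_\alpha$, according to the opposition involution. It fixes $e,h,f$, and $\lambda(\theta A)=\theta\lambda(A)=\lambda(A^{-1})$ for $A\in G$.

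Let $\cF$ be the full flag variety of $G_\C$, and let $x_0,y_0$ be the flags fixed by $N^+,N^-$. The flags $kx_0$ and $ly_0$ are transverse exactly when $l^{-1}k\in N^-TN^+$. For $m\in N^-TN^+$ let $[m]$ be its $T$-component, and define $\nu(m)\in\fa$ by $e^{\alpha(\nu(m))}=|[m]^\alpha|$ for $\alpha\in\Pi$. The \emph{cross ratio} is
\[
\CR(kx_0,k'x_0;ly_0,l'y_0)=\nu(l^{-1}k)+\nu(l'^{-1}k')-\nu(l'^{-1}k)-\nu(l^{-1}k').
\]
We also need its infinitesimal form. If $v,v'$ are tangent vectors at transverse flags, represented by holomorphic curves $k(s)x_0$ and $l(t)y_0$, we put
\[
w(v,v')=\partial_s\partial_t\log[l(t)^{-1}k(s)]\big|_{s=t=0}\in\fa_\C.
\]
Both expressions are independent of the choices and $G_\C$-invariant, and $w$ is a regular function on the set of such pairs. Interchanging the roles of the flags acts by the opposition involution, so
\begin{equation}\label{eq:swap}
\CR(\theta y,\theta y';\theta x,\theta x')=\CR(x,x';y,y'),\qquad w(\theta v',\theta v)=w(v,v').
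\end{equation}

\begin{lemma}\label{lem:closure}
Let $\fs\subset\fa$ be rational. Let $X,Y$ be sets of real flags such that each flag of $X$ is transverse to each flag of $Y$ and $\CR(X,X;Y,Y)\subset\fs$. If $v,v'$ are Zariski tangent vectors to the Zariski closures of $X,Y$ at transverse flags, then $w(v,v')\in\fs_\C$.
\end{lemma}
\begin{proof}
Let $\chi$ be a character vanishing on $\fs$. On real flags $e^{2\chi(\CR)}$ agrees with the regular function $([l^{-1}k][l'^{-1}k'][l'^{-1}k]^{-1}[l^{-1}k']^{-1})^{2\chi}$. This function is therefore equal to $1$ on the Zariski closures, where defined. Its mixed derivative along $v$ and $v'$ is $2\chi(w(v,v'))$.
\end{proof}

Identify $T_{x_0}\cF$ with $\fn^-_\C$ and $T_{y_0}\cF$ with $\fn^+_\C$. A tangent vector is \emph{principal} if it lies in the $G_\C$-orbit of $f\in T_{x_0}\cF$. The stabiliser of $f$ is $N^+$. The principal vectors at $x_0$ and $y_0$ are the sums $\sum c_\alpha f_\alpha$ and $\sum c'_\alpha e_\alpha$ with all coefficients non-zero. These are fixed by $N^+$ and $N^-$ respectively, which gives
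\begin{equation}\label{eq:w}
w_\alpha\Big(k\sum_\beta c_\beta f_\beta,\ l\sum_\beta c'_\beta e_\beta\Big)=-c_\alpha c'_\alpha\,[l^{-1}k]^{-\alpha}.
\end{equation}
In particular no coordinate of $w$ vanishes on a pair of principal vectors.

If $x,z$ are transverse to $y$, write $(x,y,z)=k(x_0,y_0,e^Yx_0)$ with $Y\in\fn^-_\C$. We set $\vv(x,y,z)=kY_{-1}\in T_x\cF$, where $Y_{-1}$ is the component of $Y$ in $\g_{-1}$. This is the velocity at $\epsilon=0$ of the curve $k\epsilon^{-h}k^{-1}z$.

An element $B\in G$ is \emph{loxodromic} if $\lambda(B)\in\fa^+$. It then has attracting and repelling flags $(B^+,B^-)=k(x_0,y_0)$ with $k\in G$, and we put $\tau_B(u)=ke^uk^{-1}$ for $u\in\fa$. Note that $\tau_{B^{-1}}(u)=\tau_B(-\theta u)$.

\begin{lemma}\label{lem:expansion}
Let $m,m_1,\dots,m_r\in G\cap N^-TN^+$.
\begin{enumerate}[label=(\alph*)]
\item As all simple roots of $u_1,\dots,u_r\in\fa$ tend to $+\infty$,
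\[
\lambda(m_1e^{u_1}\cdots m_re^{u_r})=\sum u_i+\sum\nu(m_i)+o(1).
\]
\item There are analytic maps $\Psi,x$ from a neighbourhood of $0\in\R^\Pi$ to $\fa,\cF$ such that, whenever $\epsilon=(e^{-\alpha(u)})_{\alpha\in\Pi}$ is small, $e^um$ is loxodromic with attracting flag $x(\epsilon)$ and
\[
\lambda(e^um)=u+\nu(m)+\Psi(\epsilon).
\]
We have $\Psi_\alpha(\epsilon)=\epsilon_\alpha(c_\alpha+O(|\epsilon|))$, where
\[
c=w\big(\vv(x_0,y_0,mx_0),\vv(y_0,x_0,m^{-1}y_0)\big).
\]
The curve $s\mapsto x(s,\dots,s)$ has initial velocity $\vv(x_0,y_0,mx_0)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each $\alpha\in\Pi$ take an irreducible representation of $G$ whose highest weight is a multiple of the fundamental weight of $\alpha$. In it, $e^{u_i}$ divided by its top eigenvalue converges to the projection onto the highest weight line. Continuity of the spectral radius gives (a).

For (b) use the chart $X\mapsto e^Xx_0$, $X\in\fn^-$. Here $e^u$ acts by a linear map $D_\epsilon$ whose entries are monomials in $\epsilon$, and $D_0=0$. By the implicit function theorem the fixed point equation $X=D_\epsilon(m\cdot X)$ has an analytic solution $X(\epsilon)$ with $X(0)=0$. Write $m=e^Y[m]e^Z$, and let $Y_\alpha,Z_\alpha$ be the coefficients of $f_\alpha,e_\alpha$ in $Y\in\fn^-$, $Z\in\fn^+$. Then $X(\epsilon)=\sum\epsilon_\alpha Y_\alpha f_\alpha+O(|\epsilon|^2)$.

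The element $e^{-X}e^ume^X$ lies in $TN^+$, and $\nu$ takes on it the value $u+\nu(m)+\nu(e^Ze^X)$. This lies in $\fa^+$ for small $\epsilon$. So we may take $x=e^Xx_0$ and
\[
\Psi=\nu(e^Ze^X)=\sum\epsilon_\alpha Y_\alpha Z_\alpha h_\alpha+O(|\epsilon|^2).
\]
Since $m^{-1}y_0=e^{-Z}y_0$, equation \eqref{eq:w} gives $c_\alpha=Y_\alpha Z_\alpha$. Finally, if $\epsilon_\alpha=0$, then no root occurring in $X$ involves $\alpha$. Hence $e^X$ fixes the highest weight vector of the representation above, and $\Psi_\alpha=0$. So $\Psi_\alpha$ is divisible by $\epsilon_\alpha$.
\end{proof}

\subsection{Hitchin representations}
A representation $\rho\colon\Gamma\to G$ is \emph{Hitchin} if a conjugate of it can be deformed to a discrete and faithful representation into the principal $\PSL(2,\R)$ \cite{Hitchin}. For a product this means that each component is Hitchin. The class is preserved by $\Aut(\Gamma)$ and by $\theta$. We use the following known facts.

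\begin{enumerate}[label=(H\arabic*)]
\item (\cite{LabourieAnosov}, \cite[Theorems 1.13 and 1.15]{FockGoncharov}.) For $\gamma\neq1$ the element $B=\rho(\gamma)$ is loxodromic and equals $\tau_B(\lambda(B))$. There is a continuous equivariant map $\xi_\rho$ from $\partial\Gamma$ to the real flags, with $\xi_\rho(\gamma^\pm)=\rho(\gamma)^\pm$, that sends distinct points to transverse flags and triples of distinct points to positive triples. The logarithm of a totally positive unipotent element has non-zero simple root components, so $\vv$ is principal on every such triple.

\item (\cite{LabourieAnosov,FockGoncharov,GuichardWienhard}, \cite{KLP}.) Let $\vec d$ be the $\overline{\fa^+}$-valued distance on $G/K$. Give $\widetilde\Sigma$ an invariant geodesic metric and let $\phi\colon\widetilde\Sigma\to G/K$ be continuous and equivariant. There is a constant $C$ such that
\[
\big|\vec d(\phi(p),\phi(r))-\vec d(\phi(p),\phi(q))-\vec d(\phi(q),\phi(r))\big|\leq C
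\]
whenever $q$ lies on a geodesic from $p$ to $r$. Indeed $\rho$ is Borel Anosov, so by the Morse lemma of \cite{KLP} the image of a long geodesic stays uniformly close to the diamond spanned by its endpoints. For a point of the diamond the left side vanishes.

\item (Guichard; Sambarino \cite[Theorem B and Table 1]{Sambarino}.) If $G$ is simple, the Zariski closure of $\rho(\Gamma)$ is a split simple adjoint group containing a principal $\PGL(2,\R)$. Any isomorphism between two such closures in $G$ extends to an automorphism of $G$. To deduce this from the classification of Lie algebras in \cite{Sambarino}, recall that a principal subalgebra has trivial centraliser in $G_\C$ and lies in no proper parabolic subalgebra. The proper subalgebras in the classification have no diagram automorphisms, and each isomorphism type occurs once up to $\Aut(\g)$, triality included.

\item (\cite{EellsLemaire}, \cite{SlegersAnalytic}.) The energy $E_\rho([J])$ is real analytic in $(\rho,[J])$.
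\end{enumerate}

By (H1), $\lambda(\rho(\gamma))$ and $\rho(\gamma)^\pm$ are real analytic functions of $\rho$.

\section{Toda equations}\label{sec:toda}
For a partition $\cP$ of $\Pi$ we define the rational subspace
\[
\fs_\cP=\{u\in\fa\mid\alpha(u)=\beta(u)\text{ whenever $\alpha,\beta$ lie in the same class}\}.
\]
It has dimension $|\cP|$ and contains $h$. For $I\in\cP$ let $e_I,h_I,f_I$ be the sums of $e_\alpha,h_\alpha,f_\alpha$ over $\alpha\in I$. We call $\cP$ \emph{balanced} if every $h_I$ lies in $\fs_\cP$. In that case the $h_I$ form a basis of $\fs_\cP$, so for $u\in\fs_\cP$ the coordinates $u_\alpha$ are also constant on classes.

\begin{lemma}\label{lem:balanced}
If for each class $I$ the space $\fs_\cP\otimes\C$ contains a non-zero combination of the $h_\alpha$ with $\alpha\in I$, then $\cP$ is balanced.
\end{lemma}
\begin{proof}
These combinations form a basis. Expanding $h=\sum h_I$ in this basis shows that they are multiples of the $h_I$.
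\end{proof}

Let $\cP$ be balanced and let $\fh\subset\g_\C$ be generated by the $e_I$ and $f_I$. These are eigenvectors for $\fs_\cP$, and $[e_I,f_J]=\delta_{IJ}h_I$. Hence
\[
\fh=\fh^-\oplus(\fs_\cP\otimes\C)\oplus\fh^+,
\]
where $\fh^+$ is generated by the $e_I$ and $\fh^-$ by the $f_I$. The algebra $\fh$ is perfect and stable under the compact conjugation, so it is semisimple. Let $H\subset G_\C$ be the corresponding connected group. The orbit $\cF_\cP=Hx_0$ is a copy of the flag variety of $H$. It is closed, and it contains $y_0$ because $e,f\in\fh$.

A \emph{principal curve} is a holomorphic map from a disc to $\cF$ all of whose velocities are principal.

\begin{lemma}\label{lem:translates}
Let $\cP$ be balanced.
\begin{enumerate}[label=(\alph*),nosep]
\item If $\vv(x,y,z)$ is principal, then at most one $G_\C$-translate of $\cF_\cP$ contains $x,y,z$.
\item If $B=\tau_B(\lambda(B))$ preserves a translate of $\cF_\cP$ containing $B^\pm$, then $\lambda(B)\in\fs_\cP$.
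\item A principal curve lies in at most one translate of $\cF_\cP$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call $(v,y)$ a \emph{frame} if $v$ is a principal vector based at a flag transverse to $y$. The group $G_\C$ acts simply transitively on frames. The orbit $\exp(\fh^+)y_0$ is dense in $\cF_\cP$ and closed in $N^+y_0$, so it consists of all flags of $\cF_\cP$ transverse to $x_0$. Also $\fh\cap\g_{-1}$ is spanned by the $f_I$. It follows that $H$ is transitive on the frames of $\cF_\cP$, meaning those with $v$ tangent to $\cF_\cP$ and $y\in\cF_\cP$. So a frame belongs to exactly one translate, and the stabiliser of $\cF_\cP$ is $H$.

(a) Move a translate containing $x,y,z$ to $\cF_\cP$ in such a way that $(x,y)$ goes to $(x_0,y_0)$. Since $h\in\fh$, the curve $\epsilon^{-h}z$ lies in $\cF_\cP$. So $(\vv(x,y,z),y)$ is a frame of the translate.

(b) After the same normalisation $B=e^{\lambda(B)}\in H$. Then $\Ad(B)f$ is a combination of the $f_I$, which means that $\lambda(B)\in\fs_\cP$.

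(c) We use the gauge fixing argument of \cite{DrinfeldSokolov}. Let $x(s)$ lie in two translates. Locally choose holomorphic maps $k_1(s),k_2(s)$ into the two corresponding cosets of $H$ with $k_i(s)f=x'(s)$. Then $k_i^{-1}k_i'=f+\beta_i$, where $\beta_i\in\fh$ has only components of degree $\geq0$. Moreover $k_2=k_1e^Y$ with $Y(s)\in\fn^+_\C$, and
\[
f+\beta_2=\Ad(e^{-Y})(f+\beta_1)+e^{-Y}(e^Y)'.
\]
Suppose that $Y$ has only components of degree $\geq j\geq1$. The terms of degree $j-1$ show that $[f,Y_j]\in\fh$. The splitting $\g_\C=\fh\oplus\fh^\perp$ is preserved by $\ad h$ and $\ad f$, and $\ad f$ is injective on $\g_j$. Hence $Y_j\in\fh$, and replacing $k_1$ by $k_1e^{Y_j}$ increases $j$. After finitely many steps $k_1=k_2$, so the cosets agree.
\end{proof}

A \emph{principal family} is an irreducible closed subvariety $V$ of the variety of principal vectors, all of whose elements are Zariski tangent to the closure $X_V$ of its set of base points. By generic smoothness, $V\to X_V$ has a local holomorphic section through each $v$ in a dense Zariski open subset $V^\circ$. Integrating this vector field gives a principal curve with initial velocity $v$ and all velocities in $V$.

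\begin{proposition}\label{prop:toda}
Let $V,V'$ be principal families such that the set $\Omega\subset V\times V'$ of pairs with transverse base points is non-empty. Let $\cQ$ be the partition of $\Pi$ in which $\alpha,\beta$ lie in the same class if $w_\alpha/w_\beta$ is constant on $\Omega$. Assume that the functions $w_\alpha|_\Omega$, with one $\alpha$ taken from each class, are linearly independent. Then $\cQ$ is balanced, $w(\Omega)$ spans $\fs_\cQ\otimes\C$, and $X_V\cup X_{V'}$ lies in a translate of $\cF_\cQ$.
\end{proposition}
\begin{proof}
For each vector of $V^\circ$ and of $V'^\circ$ fix a principal curve as above. Let $x(s),y(t)$ be the curves of a pair in $\Omega$. For small $s,t$ define $k(s,t)\in G_\C$ by $k\cdot(f,y_0)=(x'(s),y(t))$. Since $ky_0$ is independent of $s$ and $kf$ is independent of $t$, we have
\[
k^{-1}\partial_sk=f+u,\qquad k^{-1}\partial_tk=-\sum w_\alpha e_\alpha.
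\]
Here $u(s,t)\in\fa_\C$, and the coefficients are those of $w=w(x'(s),y'(t))$ by \eqref{eq:w}. The Maurer--Cartan equation becomes the Toda system
\[
\partial_sw_\alpha=-\alpha(u)\,w_\alpha,\qquad\partial_tu=w.
\]
The first equation shows that $u\in\fs_\cQ\otimes\C$. The second then shows that $w\in\fs_\cQ\otimes\C$, and by density this holds on all of $\Omega$.

By the independence assumption, the span of $w(\Omega)$ contains, for each class $I$, a non-zero combination of the $h_\alpha$ with $\alpha\in I$. So the span equals $\fs_\cQ\otimes\C$, and $\cQ$ is balanced by Lemma \ref{lem:balanced}. In particular $w_\alpha$ is constant on classes, and $k^{-1}dk$ takes values in the algebra $\fh$ of $\cQ$. Hence both curves lie in $k(0,0)\cF_\cQ$.

By Lemma \ref{lem:translates}(c), either curve alone determines this translate. If $(v_1,v_1')$ and $(v_2,v_2')$ lie in $\Omega\cap(V^\circ\times V'^\circ)$, then so do $(v_1,v')$ and $(v_2,v')$ for some $v'$, because $V'$ is irreducible. So all pairs give the same translate. It is closed, and hence contains $X_V$ and $X_{V'}$.
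\end{proof}

\section{Simple closed curves}\label{sec:simple}
In this section we fix a Hitchin representation $\rho\colon\Gamma\to G$ and prove Theorem \ref{thm:simple}. A \emph{standard system} is the image, under an automorphism of $\Gamma$, of the usual generators $a_1,b_1,\dots,a_g,b_g$ with $\prod a_ib_ia_i^{-1}b_i^{-1}=1$. Every element of $\cS$ occurs as $b_1$ in some standard system.

Given a standard system, we call $\Gamma_i=\langle a_i,b_i\rangle$ the $i$-th handle, and we drop the index $i$ when only one handle is involved. Let $M_i\subset\Aut(\Gamma)$ be generated by the Dehn twists $(a,b)\mapsto(ab,b)$ and $(a,b)\mapsto(a,ba)$, which fix the other generators. The chain $(a,b)\to(ab,b)\to(ab,a^{-1})\to(aba^{-1},a^{-1})$ shows that $M_i$ contains
\[
\mu_i\colon(a,b)\mapsto(aba^{-1},a^{-1}),\qquad
\delta_i=\mu_i^2\colon(a,b)\mapsto([a,b]a^{-1},ab^{-1}a^{-1}).
\]
Direct substitution shows that $\delta_i$ is central in $M_i$ and that $\delta_i^2$ acts on $\Gamma_i$ as conjugation by $[a,b]=aba^{-1}b^{-1}$.

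Let $\sigma$ be Hitchin and write $A_i=\sigma(a_i)$, $B_i=\sigma(b_i)$. A \emph{twist} of $\sigma$ with parameter $u\in\fa$ replaces one pair $(A,B)$ by
\[
(A\tau_B(u),B)\qquad\text{or}\qquad(A,B\tau_A(u)).
\]
The commutator is unchanged, so the result is a Hitchin representation. It depends analytically on $(\sigma,u)$. The parameters $u=n\lambda(B)$ and $u=n\lambda(A)$ respectively give the powers of the two Dehn twists.

We will apply Lemma \ref{lem:expansion}(b) to $m=k^{-1}A^{\pm1}k$, where $k(x_0,y_0)$ is $(B^+,B^-)$ or $(B^-,B^+)$. The element $a$ moves both fixed points of $b$ off the set $\{b^+,b^-\}$. By (H1) and \eqref{eq:w}, the lemma therefore applies and \emph{all the coefficients $c_\alpha$ are non-zero}.

\begin{proposition}\label{prop:subspace}
There is a balanced partition $\cP$ such that $\fs=\fs_\cP$ has the following properties.
\begin{enumerate}[label=(\alph*),nosep]
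\item If $\sigma$ is obtained from $\rho$ by finitely many twists with parameters in $\fs$, then $\lambda(\sigma(\cS))\subset\fs$.
\item The set $\lambda(\rho(\cS))$ is Zariski dense in $\fs$. In particular $\theta\fs=\fs$.
\end{enumerate}
\end{proposition}
\begin{proof}
\emph{Step 1: definition of $\fs$.} Let $Z\subset\Hom(\Gamma,G)$ be the real Zariski closure of the $\Aut(\Gamma)$-orbit of $\rho$. Its non-singular locus is invariant, non-empty and Zariski open, so it contains $\rho$. Choose a neighbourhood $U$ of $\rho$ in $Z$ that is a connected analytic manifold and consists of Hitchin representations.

For $\gamma\in\cS$ let $\fs_\gamma$ be the smallest rational subspace containing $\lambda(\sigma(\gamma))$ for all $\sigma\in U$. Call $\sigma\in U$ \emph{generic} if no $\lambda(\sigma(\gamma))$ with $\gamma\in\cS$ lies in a proper rational subspace of $\fs_\gamma$. Generic points are dense by Baire's theorem. For generic $\sigma$, the powers of $\sigma(\gamma)$ are Zariski dense in $\tau_{\sigma(\gamma)}(\fs_\gamma)$.

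Consider a handle $\langle a,b\rangle$ of any standard system. Since $Z$ is invariant under Dehn twists, it contains the twists $(A\tau_B(u),B)$ with $u\in\fs_b$ of each generic $\sigma$. By continuity it contains those of $\rho$, and these lie in $U$ when $u$ is small. Therefore
\begin{equation}\label{eq:twisted}
\lambda\big(\rho(a)\tau_{\rho(b)}(u)\big)\in\fs_a
\end{equation}
for small $u\in\fs_b$, and by analyticity for all $u\in\fs_b$. Letting $u$ tend to infinity along rays in the non-empty open cone $\fs_b\cap\fa^+$ of $\fs_b$, we obtain $\fs_b\subset\fs_a$ from Lemma \ref{lem:expansion}(a). The other twist gives $\fs_a\subset\fs_b$. Applying this to the handle $(aba^{-1},a^{-1})$ shows that $\fs_{a^{-1}}=\fs_a$ as well.

Any two non-separating simple closed curves are joined by a chain in which consecutive curves meet once \cite[Chapter 4]{FarbMargalit}. So $\fs=\fs_\gamma$ is independent of $\gamma$. A finite sequence of twists of $\rho$ with small parameters in $\fs$ stays in $U$. Hence (a) holds for small parameters, and by analyticity for all parameters.

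\emph{Step 2: the partition.} Let $\cP$ group the simple roots according to their restrictions to $\fs$, so that $\fs\subset\fs_\cP$. Apply Lemma \ref{lem:expansion}(b) to \eqref{eq:twisted}. We find that $\nu(m)\in\fs$, and that $\Psi(\epsilon)\in\fs$ whenever $\epsilon$ is small and comes from some $u\in\fs$.

Choose $u\in\fs\cap\fa^+$ on which roots of different classes take different values. Along the ray $tu$ we have $\Psi_\alpha\sim c_\alpha e^{-t\alpha(u)}$. Taking one $\alpha$ from each class gives $|\cP|$ linearly independent functions of $t$. So $\dim\fs\geq|\cP|$, and $\fs=\fs_\cP$. The common values $\epsilon_I$ of the $\epsilon_\alpha$, $\alpha\in I$, can now be varied independently. Differentiating $\Psi$ with respect to $\epsilon_I$ at $0$ gives $\sum_{\alpha\in I}c_\alpha h_\alpha\in\fs$. By Lemma \ref{lem:balanced}, $\cP$ is balanced.

\emph{Step 3: good curves.} Call $\gamma\in\cS$ \emph{good} if roots of different classes take different values on $\lambda(\rho(\gamma))$. We claim that good elements exist. Consider the finitely many subtori of $T$ with Lie algebras $\fs_\C\cap\ker(\alpha-\beta)$, where $\alpha,\beta$ lie in different classes. Let $Y\subset G_\C$ be the set of elements whose semisimple part is conjugate into one of them. It is Zariski closed, because the map from $T$ to its quotient by the Weyl group is finite. If no element is good, then $\rho(\cS)\subset Y$, and hence $\sigma(\cS)\subset Y$ for all $\sigma\in Z$. But for generic $\sigma$ and $\gamma\in\cS$, the powers of $\sigma(\gamma)$ are dense in a torus of dimension $\dim\fs$. This is a contradiction.

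\emph{Step 4: density.} Suppose that a non-zero polynomial $P$ on $\fs$ vanishes on the Jordan projections of all good elements. Take $P$ of least degree $d$, and let $P_j$ be its homogeneous parts. By Step 3, $d\geq1$.

Let $b$ be good, complete it to a handle $\langle a,b\rangle$, and put $u=\lambda(\rho(b))$ and $\epsilon(n)=(e^{-n\alpha(u)})_\alpha$. For large $n$ the element $ab^n$ is good, so
\[
0=P\big(nu+\nu(m)+\Psi(\epsilon(n))\big)=\sum_{j=0}^dn^jF_j(\epsilon(n)).
\]
Here the $F_j$ are analytic near $0$, and
\[
F_{d-1}=P_{d-1}(u)+dP_d|_u\big(\nu(m)+\Psi\big).
\]
By its power series expansion, each $F_j(\epsilon(n))$ either vanishes for all large $n$ or is asymptotic to $Ce^{-\kappa n}$ with $C\neq0$. The non-zero summands thus have different orders of growth, so there are none. From $F_{d-1}(\epsilon(n))=0$ and $\Psi(0)=0$ we get $dP_d|_u(\Psi(\epsilon(n)))=0$.

The coefficients of $\Psi(\epsilon(n))$ in the basis $h_I$ decay at exact exponential rates, which are distinct because $b$ is good. Hence $dP_d|_u(h_I)=0$ for every $I$. So all partial derivatives of $P_d$ vanish on the Jordan projections of good elements. This contradicts the minimality of $d$, and proves the density in (b). Finally $\theta\fs=\fs$ because $\cS$ is closed under inversion.
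\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:simple}]
Since $\bar\lambda_\rho=\lambda\circ\rho$ on $\cS$, Proposition \ref{prop:subspace} reduces the theorem to the inclusion $\bar\lambda_\rho(\Gamma)\subset\fs$.

Fix a standard system. Let $\cO$ be the set of representations obtained from $\rho$ by finitely many twists in this system with parameters in $\fs$. The restrictions of $\sigma\in\cO$ to the different handles can be chosen independently. By Proposition \ref{prop:subspace}(a), $\cO$ is preserved by precomposition with each $M_i$.

\emph{Step 1: principal families.} For $g\geq3$ put $\hat\sigma=\sigma$. For $g=2$ the automorphism $\delta_1\delta_2^{-1}$ has inner square and acts as $-1$ on homology, so we may take it to be $\iota$. In this case we put
\[
\hat\sigma=(\sigma,\ \theta\circ\sigma\circ\iota)\colon\Gamma\to G\times G
\]
and embed $\fs$ diagonally in $\fa\oplus\fa$ when it is used for twisting or rescaling. In both cases $\hat\sigma$ is Hitchin, $\hat\sigma|_{\Gamma_i}$ depends only on $\sigma|_{\Gamma_i}$, and $\sigma\mapsto\hat\sigma$ commutes with $M_i$. It also commutes with the twists $(A\tau_B(u),B)$. Indeed, the identity
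\[
[A,B]\,\tau_B(-u)A^{-1}=[A,B]A^{-1}\,\tau_{AB^{-1}A^{-1}}(\theta u)
\]
shows that precomposition with $\delta_i^{\pm1}$ changes the parameter $u$ to $\theta u$, and composition with $\theta$ changes it back.

For any Hitchin representation $\sigma$ define the principal vector
\[
v_i(\sigma)=\vv(B_i^+,B_i^-,A_i^{-1}B_i^+).
\]
By \emph{rescaling} by $u\in\fs$ we mean the automorphism $kf\mapsto ke^uf$ of the variety of principal vectors. Let $V_i$ be the Zariski closure in this variety of all rescalings of the vectors $v_i(\hat\sigma)$, $\sigma\in\cO$. Let $X_i$ be the Zariski closure of their base points $\hat\sigma(b_i)^+$.

The set $\cO$ is an increasing union of analytic images of spaces $\fs^N$, so $V_i$ is irreducible. Now write $(A,B)$ for the $i$-th pair of $\hat\sigma$. Twisting by $-th-u$ and then precomposing with $\mu_i$ sends $b_i$ to $\tau_B(th+u)A^{-1}$. The attracting flag of this element therefore lies in $X_i$. By Lemma \ref{lem:expansion}(b) it is an analytic function of $s=e^{-t}$ near $s=0$, and its initial velocity is the rescaling of $v_i(\hat\sigma)$ by $u$. So $V_i$ is a principal family.

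\emph{Step 2: a linear relation.} The product $a_1a_2\cdots a_g$ lies in $\cS$. To see this, cut $\Sigma$ along the curves $a_i$. The resulting planar surface has standard boundary generators $a_1,\,b_1a_1^{-1}b_1^{-1},\,a_2,\dots$, and an ordered subproduct of such generators is simple. It is non-separating since it is non-zero in homology.

For $\sigma\in\cO$ choose $k_i\in G$, depending only on $\sigma|_{\Gamma_i}$, with $k_i(x_0,y_0)=(B_i^-,B_i^+)$. Proposition \ref{prop:subspace}(a) gives $\lambda(A_1B_1^{-n}\cdots A_gB_g^{-n})\in\fs$. Letting $n\to\infty$ in Lemma \ref{lem:expansion}(a), we obtain
\begin{equation}\label{eq:cycle}
\sum_{i\in\Z/g\Z}\nu(k_i^{-1}A_{i+1}k_{i+1})\in\fs.
\end{equation}
The $i$-th term pairs the transverse flags $p_{i+1}$ and $q_i$, where
\[
p_i=A_iB_i^-=(\sigma\circ\delta_i)(b_i)^+,\qquad q_i=B_i^+.
\]
Let $1\leq i<g$. Make two choices for the restriction of $\sigma$ to $\Gamma_i$ and two for its restriction to $\Gamma_{i+1}$, keeping the other handles fixed. In the alternating sum of the four instances of \eqref{eq:cycle}, only terms that involve both handles survive.

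If $g\geq3$ there is one such term, so $\CR(p_{i+1},p'_{i+1};q_i,q'_i)\in\fs$. Lemma \ref{lem:closure} then gives
\begin{equation}\label{eq:high}
w\in\fs_\C\quad\text{on the transverse pairs in }V_{i+1}\times V_i.
\end{equation}

If $g=2$ there are two such terms, so $\CR(p_2,p_2';q_1,q_1')+\CR(p_1,p_1';q_2,q_2')\in\fs$. The attracting flags of $b_2$ and $b_1$ under $\hat\sigma\circ\delta_2$ are $(p_2,\theta q_2)$ and $(q_1,\theta p_1)$. Write $w=(w^1,w^2)$ for the pairing of $G\times G$. Then \eqref{eq:swap} and Lemma \ref{lem:closure} give
\begin{equation}\label{eq:sum}
w^1+w^2\in\fs_\C\quad\text{on the transverse pairs in }V_2\times V_1.
\end{equation}

\emph{Step 3: a quadratic relation in genus two.} Let $g=2$. We claim that on the transverse pairs in $V_2\times V_1$,
\begin{equation}\label{eq:product}
w^1_\alpha w^2_\alpha\quad\text{depends only on the class of $\alpha$ in $\cP$.}
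\end{equation}
Rescaling the first or the second vector by $u\in\fs$ multiplies $w^j_\alpha$ by $e^{-\alpha(u)}$ or $e^{-\alpha(\theta u)}$ respectively, and so preserves \eqref{eq:product}. By density it suffices to check the claim on the pairs $(v_2(\hat\sigma\circ\delta_2),v_1(\hat\sigma))$ with $\sigma\in\cO$.

Put $v_i=v_i(\sigma)$ and $\bar v_i=\vv(B_i^-,B_i^+,A_iB_i^-)$. The formula for $\delta_i$ gives $v_i(\sigma\circ\delta_i)=A_iB_i\bar v_i$. Using \eqref{eq:swap}, we see that on our pair
\[
w^1=w(A_2B_2\bar v_2,v_1),\qquad w^2=w(A_1B_1\bar v_1,v_2).
\]
The vector $\bar v_i$ is based at $k_ix_0$ and $v_i$ is based at $k_iy_0$. So \eqref{eq:w} yields
\[
|w^1_\alpha w^2_\alpha|=|w_\alpha(\bar v_1,v_1)\,w_\alpha(\bar v_2,v_2)|\;e^{-\alpha(u)},
\]
where $u=\nu(k_1^{-1}A_2B_2k_2)+\nu(k_2^{-1}A_1B_1k_1)$. We have $u\in\fs$, by \eqref{eq:cycle} for the pairs $(A_iB_i,B_i)$. Moreover $w(\bar v_i,v_i)\in\fs$, because by Lemma \ref{lem:expansion}(b) it is the coefficient of $e^{-t}$ in the expansion of $\lambda(A_i\tau_{B_i}(-th))\in\fs$. Since $\cP$ is balanced, this proves \eqref{eq:product} up to sign.

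The number $w^1_\alpha w^2_\alpha$ is defined by the same formulas for every Hitchin representation $\sigma$. It is real, non-zero, continuous in $\sigma$ and invariant under conjugation. If $\sigma$ takes values in the principal $\PSL(2,\R)$, it is independent of $\alpha$ by \eqref{eq:w}. So its sign is always independent of $\alpha$, and the claim follows.

\emph{Step 4: the Toda equations.} Consider the coordinates of $w$ on $V_{i+1}\times V_i$ that belong to a single class $I\in\cP$. If $g\geq3$ they are all equal, by \eqref{eq:high}. If $g=2$, then by \eqref{eq:sum} and \eqref{eq:product} the pairs $w^1_\alpha,w^2_\alpha$ with $\alpha\in I$ have the same sum and the same product. As $V_2\times V_1$ is irreducible, at most two distinct functions occur among them.

Coordinates that belong to different classes of $\cP$ transform by different characters under rescaling of $V_{i+1}$. A linear relation between the coordinates therefore splits into one relation for each class of $\cP$. Two non-proportional functions are linearly independent, so the hypothesis of Proposition \ref{prop:toda} holds. We conclude that $X_i\cup X_{i+1}$ lies in a translate $\cF_i$ of $\cF_\cQ$. If $g\geq3$, then $\cQ=\cP$ for every $i$. If $g=2$, then $\cQ$ is a balanced partition of the simple roots of $G\times G$, and \eqref{eq:sum} gives
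\begin{equation}\label{eq:Q}
\fs_\cQ\subset\{(u^1,u^2)\mid u^1+u^2\in\fs\}.
\end{equation}

\emph{Step 5: invariance.} Let $\Lambda_i\subset\partial\Gamma$ be the closure of the $M_i$-orbit of $b_i^+$, so that $\xi_{\hat\rho}(\Lambda_i)\subset X_i$. This set contains $a^-=\mu(b^+)$, hence the points $(ab^n)^-$, and hence their limit $b^-$. Applying $\mu$, $\delta$ and $\mu^{-1}$ to $b^\pm$, we see that it also contains $a^\pm$, $a\cdot b^\pm$ and $b\cdot a^\pm$. Thus $\Lambda_i\cap a_i\Lambda_i$ and $\Lambda_i\cap b_i\Lambda_i$ each contain at least four points.

By (H1) and Lemma \ref{lem:translates}(a), two translates of $\cF_\cQ$ that share three points of $\xi_{\hat\rho}(\partial\Gamma)$ are equal. So all the $\cF_i$ coincide, and this translate is preserved by every $\hat\rho(a_j)$ and $\hat\rho(b_j)$. It is closed and $\Gamma$ acts minimally on $\partial\Gamma$, so it contains $\xi_{\hat\rho}(\partial\Gamma)$. Lemma \ref{lem:translates}(b) now gives $\lambda(\hat\rho(\gamma))\in\fs_\cQ$ for all $\gamma\in\Gamma$. For $g\geq3$ this says that $\bar\lambda_\rho(\gamma)\in\fs$. For $g=2$ the same conclusion follows from \eqref{eq:Q}.
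\end{proof}

\section{Pluriharmonicity}\label{sec:energy}
For non-positively curved surfaces and for Kleinian groups, Slegers \cite{SlegersSpectrum} recovered simple lengths from the values of the energy. We need to recover them from the Levi form alone. To do so we study the boundary behaviour of the energy on a whole Teichm\"uller disc.

\begin{proposition}\label{prop:levi}
Let $\rho_1,\dots,\rho_r$ be Hitchin representations and let $c_j\in\R$. If $\sum c_j\omega_{\rho_j}=0$ on a non-empty open subset of $\Teich$, then $\sum c_j|\lambda(\rho_j(\gamma))|^2=0$ for all $\gamma\in\cS$.
\end{proposition}
\begin{proof}
Take the unit square in $\C$ and glue its vertical sides. Cut the top and the bottom into $2g-1$ equal intervals, and glue these by translations in reversed order. The result is a translation surface of genus $g$ and area one. It consists of a single horizontal cylinder, whose core curve is non-separating. Identify it with $\Sigma$ so that the core curve is $\gamma$. The metrics $|dz+\zeta\,d\bar z|^2$ with $|\zeta|<1$ define a holomorphic disc $\zeta\mapsto[J_\zeta]$ in $\Teich$.

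Let $\rho$ be one of the $\rho_j$ and put $\ell=|\lambda(\rho(\gamma))|$. Below, $\phi$ ranges over the continuous equivariant maps $\widetilde\Sigma\to G/K$ that have finite energy and are locally Lipschitz away from the cone points. This class does not depend on $\zeta$, and the harmonic map minimises the energy in it. Let $\partial_\vartheta$ be the unit vector field of direction $\vartheta$. For $\zeta=-se^{2i\vartheta}$ and $R=\frac{1+s}{1-s}$ we have
\[
\frac2R\,E_\rho([J_\zeta])=\inf_\phi\int_\Sigma|\partial_\vartheta\phi|^2+R^{-2}|\partial_{\vartheta+\pi/2}\phi|^2,
\]
where the integral is taken with respect to flat area. This quantity is at most $2E_\rho([J_0])$, and as $s\to1$ it decreases to
\[
D_\rho(\vartheta)=\inf_\phi\int_\Sigma|\partial_\vartheta\phi|^2.
\]

By (H4), $\sum c_jE_{\rho_j}$ is pluriharmonic on all of $\Teich$, and hence harmonic on the disc. Each of its Fourier coefficients on the circle $|\zeta|=s$ therefore stays bounded as $s\to1$. Dividing by $R$ and using dominated convergence, we find that all Fourier coefficients of $\sum c_jD_{\rho_j}$ vanish. So this function is zero almost everywhere, and it remains to prove that
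\begin{equation}\label{eq:limit}
\lim_{\vartheta\downarrow0}D_\rho(\vartheta)=\ell^2.
\end{equation}

For the upper bound, fix an equivariant map $\phi_0$ that is Lipschitz for the flat metric, and a unit speed axis $\eta$ of $\rho(\gamma)$. Let $\R\times[0,1]$ be the lift of the cylinder preserved by $\gamma$. Put $\phi(x,y)=\eta(\ell x)$ for $\varepsilon\leq y\leq1-\varepsilon$. On the two remaining strips interpolate along geodesics to the boundary values of $\phi_0$, and then extend equivariantly. By convexity of the distance in $G/K$, the horizontal derivative of $\phi$ is bounded independently of $\varepsilon$. Hence $D_\rho(0)\leq\ell^2$. As an infimum of continuous functions, $D_\rho$ is upper semicontinuous. So $\limsup_{\vartheta\to0}D_\rho(\vartheta)\leq\ell^2$.

For the lower bound, let $0<\vartheta<\pi/2$ and let $p_t$ be a non-singular trajectory of $\partial_\vartheta$ in $\widetilde\Sigma$. It is a geodesic, since the flat metric is CAT(0). Each crossing of a lifted cylinder takes time $1/\sin\vartheta$ and moves a horizontal distance $\cot\vartheta$. The $\vec d$-distance between the $\phi_0$-images of its endpoints is therefore $\cot\vartheta\cdot\lambda(\rho(\gamma))+O(1)$, uniformly in $\vartheta$ and in the crossing. By (H2), $n$ consecutive crossings give $n\cot\vartheta\cdot\lambda(\rho(\gamma))+O(n)$. Thus
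\[
\liminf_{t\to\infty}\tfrac1t\,d\big(\phi_0(p_0),\phi_0(p_t)\big)\geq\ell\cos\vartheta-C\sin\vartheta
\]
with $C$ independent of $\vartheta$. Every $\phi$ is at bounded distance from $\phi_0$, so it satisfies this inequality with the same $C$. The flow preserves area, and hence
\[
\int_\Sigma|\partial_\vartheta\phi|\geq\int_\Sigma\tfrac1t\,d\big(\phi(p_0),\phi(p_t)\big)\,dp_0
\]
for all $t>0$. Fatou's lemma and the Cauchy--Schwarz inequality now give $D_\rho(\vartheta)^{1/2}\geq\ell\cos\vartheta-C\sin\vartheta$. This proves \eqref{eq:limit}.
\end{proof}

\section{Proof of the rigidity theorems}\label{sec:proof}
Write $\fs(\rho)$ for the span of $\bar\lambda_\rho(\Gamma)$. It meets $\fa^+$, so it is non-zero.

\begin{lemma}\label{lem:sum}
Let $\rho_1,\dots,\rho_r$ be pairwise inequivalent Hitchin representations into simple groups, and let $\rho=(\rho_1,\dots,\rho_r)$. Then $\fs(\rho)=\bigoplus_j\fs(\rho_j)$.
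\end{lemma}
\begin{proof}
Let $L$ and $L_j$ be the Zariski closures of the images of $\hat\rho$ and $\hat\rho_j$, in the notation of Section \ref{sec:simple}. By (H3), $L$ is a subgroup of a product of simple adjoint groups that surjects onto each factor. By Goursat's lemma it is a product of diagonal subgroups, and two factors are linked only if an isomorphism carries one of the corresponding representations to the other. Since the $\rho_j$ are inequivalent, $L=\prod L_j$.

After a conjugation the Lie algebra of $L$ contains $e,h,f$. Its intersection with $\fa$ is then a Cartan subspace. Each simple root of the ambient group restricts to a weight occurring in $e$, and hence to a positive root of $L$. So the Jordan projection of $L$ is the restriction of the ambient one. By Benoist's theorem \cite{Benoist}, the Jordan projections of a Zariski dense subgroup of a semisimple group span its Cartan subspace. Hence the span of $\lambda(\hat\rho(\Gamma))$ is the direct sum of the spans of the $\lambda(\hat\rho_j(\Gamma))$. The lemma follows, since each $\bar\lambda_{\rho_j}$ is a linear function of $\lambda\circ\hat\rho_j$.
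\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:independent}]
Suppose that $\sum c_j\omega_{\rho_j}=0$ on a non-empty open set. By Proposition \ref{prop:levi}, the quadratic form $(u_1,\dots,u_r)\mapsto\sum c_j|u_j|^2$ vanishes on $\lambda(\rho(\cS))$, where $\rho=(\rho_1,\dots,\rho_r)$. By Theorem \ref{thm:simple} and Lemma \ref{lem:sum} it vanishes on $\bigoplus\fs(\rho_j)$. So every $c_j$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Automorphisms of $G$ induce isometries of $G/K$, and in genus two the hyperelliptic involution acts trivially on $\Teich$. So (iii) implies (i), which implies (ii). If (ii) holds, then $\rho$ and $\sigma$ are equivalent by Theorem \ref{thm:independent}. By (H3) the isomorphism between their Zariski closures extends to an automorphism of $G$, which gives (iii).
\end{proof}

In the corollaries $G$ is simple and $\rho,\sigma\colon\Gamma\to G$ are Hitchin. The first applies to the square of the translation length in $G/K$, to each simple root and to each fundamental weight.

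\begin{corollary}\label{cor:length}
Let $P$ be a non-constant homogeneous polynomial on $\fa$ that is positive on $\fa^+$. If $P(\lambda(\rho(\gamma)))=P(\lambda(\sigma(\gamma)))$ for all $\gamma\in\cS$, then $\rho$ and $\sigma$ satisfy condition (iii) of Theorem \ref{thm:main}.
\end{corollary}
\begin{proof}
Otherwise $\rho$ and $\sigma$ are inequivalent, by (H3). Theorem \ref{thm:simple} and Lemma \ref{lem:sum} then give $P(u)=P(u')$ for all $u\in\fs(\rho)$ and $u'\in\fs(\sigma)$. This fails for $u\in\fs(\rho)\cap\fa^+$ and $u'=0$.
\end{proof}

The second corollary concerns the groups treated in \cite{SlegersPsh}, for which $\omega_\rho$ is a K\"ahler form.

\begin{corollary}\label{cor:kahler}
The K\"ahler manifolds $(\Teich,\omega_\rho)$ and $(\Teich,\omega_\sigma)$ are holomorphically isometric if and only if $\sigma=\psi\circ\rho\circ\varphi$ for some $\psi\in\Aut(G)$ and some orientation preserving $\varphi\in\Aut(\Gamma)$.
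\end{corollary}
\begin{proof}
By Royden's theorem \cite{Royden}, every biholomorphism of $\Teich$ is induced by a mapping class. The assignment $\rho\mapsto\omega_\rho$ is equivariant for the mapping class group, so the statement follows from Theorem \ref{thm:main}.
\end{proof}

Finally, an argument of Sontag \cite{Sontag} reduces the energy functional to finitely many of its values.

\begin{corollary}\label{cor:finite}
Let $d=(2g-2)\dim G$ be the dimension of the Hitchin component. Every non-empty open subset of $\Teich$ contains $2d+1$ points with the following property: any Hitchin representations $\rho,\sigma\colon\Gamma\to G$ whose energies agree at these points satisfy condition (iii) of Theorem \ref{thm:main}.
\end{corollary}
\begin{proof}
The pairs $([\rho],[\sigma])$ with $E_\rho\neq E_\sigma$ form an analytic manifold of dimension $2d$. Suppose we are given countably many connected analytic submanifolds of it, each of dimension at most $j$. By (H4) and Baire's theorem there is a point $[J]$ in the given open set such that $E_\rho([J])-E_\sigma([J])$ vanishes identically on none of them. Its zeros on them form a countable union of connected analytic submanifolds of dimension at most $j-1$. After $2d+1$ such steps no pair remains. So agreement at the chosen points implies $E_\rho=E_\sigma$, and Theorem \ref{thm:main} applies.
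\end{proof}

\begin{thebibliography}{99}\small

\bibitem{Benoist} Y.~Benoist, \emph{Propri\'et\'es asymptotiques des groupes lin\'eaires}, Geom. Funct. Anal. 7 (1997).

\bibitem{BridgemanCanary} M.~Bridgeman and R.~Canary, \emph{Simple length rigidity for Kleinian surface groups and applications}, Comment. Math. Helv. 92 (2017).

\bibitem{BCL} M.~Bridgeman, R.~Canary and F.~Labourie, \emph{Simple length rigidity for Hitchin representations}, Adv. Math. 360 (2020).

\bibitem{DalboKim} F.~Dal'Bo and I.~Kim, \emph{Marked length rigidity for symmetric spaces}, Comment. Math. Helv. 77 (2002).

\bibitem{DrinfeldSokolov} V.~Drinfeld and V.~Sokolov, \emph{Lie algebras and equations of Korteweg--de Vries type}, J. Soviet Math. 30 (1985).

\bibitem{EellsLemaire} J.~Eells and L.~Lemaire, \emph{Deformations of metrics and associated harmonic maps}, Proc. Indian Acad. Sci. Math. Sci. 90 (1981).

\bibitem{FarbMargalit} B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

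\bibitem{FockGoncharov} V.~Fock and A.~Goncharov, \emph{Moduli spaces of local systems and higher Teichm\"uller theory}, Publ. Math. IH\'ES 103 (2006).

\bibitem{Goldman} W.~Goldman, \emph{Ergodic theory on moduli spaces}, Ann. of Math. 146 (1997).

\bibitem{GuichardWienhard} O.~Guichard and A.~Wienhard, \emph{Anosov representations: domains of discontinuity and applications}, Invent. Math. 190 (2012).

\bibitem{HaasSusskind} A.~Haas and P.~Susskind, \emph{The geometry of the hyperelliptic involution in genus two}, Proc. Amer. Math. Soc. 105 (1989).

\bibitem{Hitchin} N.~Hitchin, \emph{Lie groups and Teichm\"uller space}, Topology 31 (1992).

\bibitem{KLP} M.~Kapovich, B.~Leeb and J.~Porti, \emph{A Morse lemma for quasigeodesics in symmetric spaces and euclidean buildings}, Geom. Topol. 22 (2018).

\bibitem{LabourieAnosov} F.~Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006).

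\bibitem{LabourieEnergy} F.~Labourie, \emph{Cross ratios, Anosov representations and the energy functional on Teichm\"uller space}, Ann. Sci. \'Ec. Norm. Sup\'er. 41 (2008).

\bibitem{LeznovSaveliev} A.~Leznov and M.~Saveliev, \emph{Group-theoretical methods for integration of nonlinear dynamical systems}, Birkh\"auser, 1992.

\bibitem{Royden} H.~Royden, \emph{Automorphisms and isometries of Teichm\"uller space}, in: Advances in the theory of Riemann surfaces, Ann. of Math. Studies 66, 1971.

\bibitem{SagmanSmillie} N.~Sagman and P.~Smillie, \emph{Unstable minimal surfaces in symmetric spaces of non-compact type}, arXiv:2208.04885.

\bibitem{Sambarino} A.~Sambarino, \emph{Infinitesimal Zariski closures of positive representations}, J. Differential Geom. 128 (2024), arXiv:2012.10276.

\bibitem{SlegersPsh} I.~Slegers, \emph{Strict plurisubharmonicity of the energy on Teichm\"uller space associated to Hitchin representations}, arXiv:2011.03936.

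\bibitem{SlegersSpectrum} I.~Slegers, \emph{The energy spectrum of metrics on surfaces}, arXiv:2104.09450.

\bibitem{SlegersAnalytic} I.~Slegers, \emph{Equivariant harmonic maps depend real analytically on the representation}, Manuscripta Math. 169 (2022).

\bibitem{Sontag} E.~Sontag, \emph{For differential equations with $r$ parameters, $2r+1$ experiments are enough for identification}, J. Nonlinear Sci. 12 (2002).

\bibitem{Hilbert} \emph{Simple Hilbert length rigidity for Hitchin representations}, preprint, arXiv:2612.16684.

\end{thebibliography}

\end{document}
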